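\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rhobar}{{\overline{\rho}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{On the Fermat-type equation $x^2-2y^6=z^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
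We prove that, for every prime $p\ge17$, the primitive solutions $(a,b,c)$ of $x^2-2y^6=z^p$ with $b\neq0$ satisfy $|c|<(40p)^{121}|b|^{14/p}$. If $b$ has $\nu$ distinct prime factors and $p\ge 16\nu+26$, we also bound $|c|$ by an explicit power of $40p$ whose exponent depends only on $\nu$.

The proof rests on an explicit form of Runge's method for modular curves attached to normalizers of Cartan subgroups. It uses points with complex multiplication in place of cusps, and so applies in the non-split case.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Fermat-type equation
\begin{equation}\label{E:main}
x^2-2y^6=z^p,
\end{equation}
where $p$ is an odd prime. An integer solution $(a,b,c)$ is \emph{primitive} if $\gcd(a,b,c)=1$.

The modular method often leaves a newform that cannot be discarded by comparing traces of Frobenius. For $x^3+y^3=z^p$, Freitas \cite{F} discards it for half of the primes by a symplectic argument. No local argument can succeed when the newform comes from a primitive solution that exists for every $p$. This is the case for \eqref{E:main}, because of the solutions $(\pm1,\pm1,-1)$.

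Chen \cite{Chen} observed that these solutions give a Frey curve with complex multiplication. The mod~$p$ image attached to any other solution should then normalize a Cartan subgroup. He used this to treat \eqref{E:main} for $p$ in certain residue classes, in which the Cartan subgroup is split. Most of the later work concerns $y=1$, that is, the Lebesgue--Nagell equation
\begin{equation}\label{E:LN}
x^2-2=z^p.
\end{equation}

\begin{theorem}[Chen 2012, \cite{Chen}]
If $p\equiv1,5,7,11\pmod{24}$, then every integer solution of \eqref{E:LN} has $z=-1$.
\end{theorem}

\begin{theorem}[Katz--Pratt 2025, \cite{KP}]\label{T:KP}
An integer solution of \eqref{E:LN} with $z\ne-1$ satisfies $17\le p\le911$ and $z>10^{1000}$.
\end{theorem}

\begin{theorem}[Lombardo 2026, \cite{L}]\label{T:L}
For every odd prime $p$, every integer solution of \eqref{E:LN} has $z=-1$.
\end{theorem}

Our main result concerns the ternary equation and puts no congruence condition on $p$.

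\begin{theorem}\label{T:Main}
Let $p\ge17$ be a prime and $(a,b,c)$ a primitive solution of \eqref{E:main} with $b\ne0$. Let $\nu$ be the number of distinct primes dividing $b$. Then
\begin{enumerate}
\item $|c|<(40p)^{121}\,|b|^{14/p}$;
\item if $p\ge16\nu+26$, then $|c|<(40p)^{100(2\nu+3)^2}$.
\end{enumerate}
\end{theorem}

The bound in (2) does not depend on the size of the primes dividing $b$. For example, when $p\ge43$ it gives $|z|<(40p)^{2500}$ for the coprime solutions of all the equations $x^2-2q^{6k}=z^p$ with $q$ prime and $k\ge0$.

Theorem~\ref{T:Main} falls short of a resolution of \eqref{E:main}: we do not show that $|c|=1$. For $b=1$ and $17\le p\le911$, part (1) gives $|c|<10^{553}$, so together with Theorem~\ref{T:KP} it yields a second proof of Theorem~\ref{T:L}. That result is Lombardo's, and we do not use it.

The main tool is the following statement about elliptic curves, which involves no Diophantine equation. For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual absolute value of $\Q$ below $v$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. The height of $\alpha\in K$ is $h(\alpha)=\sum_v n_v\log\max(1,|\alpha|_v)$. For $\alpha\ne0,1$ consider the curve
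\begin{equation}\label{E:Ealpha}
E_\alpha : Y^2+3XY+\alpha Y=X^3,\qquad j(E_\alpha)=\frac{27(9-8\alpha)^3}{\alpha^3(1-\alpha)}.
\end{equation}

\begin{theorem}\label{T:Runge}
Let $K$ be a number field, $\alpha\in K\setminus\{0,1\}$ and $p\ge5$ a prime. Suppose that $\rhobar_{E_\alpha,p}(G_K)$ normalizes a Cartan subgroup, split or non-split. Put
\[
C=\log(40p),\qquad H=h(\alpha)+2C,\qquad M_v=n_v\max(0,\log|\alpha|_v-3C).
\]
\begin{enumerate}
\item Let $v$ be any place of $K$. Put $\delta=1$ if $v$ is real and $\delta=2$ otherwise. Then
\[
M_v^2\le 12\delta(p+1)CH+\frac{8\delta^2H^2}{(p-2)^2}.
\]
\item Let $r\ge3$. If $|\alpha|_v>1$ for at most $r$ places and $p\ge8r+2$, then $H\le50r^2pC$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:j}
Let $E/\Q$ be an elliptic curve with $j(E)\ne0,1728$ whose mod~$p$ image normalizes a Cartan subgroup. If the numerator of $j(E)$ has $\nu$ distinct prime factors and $p\ge32\nu+34$, then $h(j(E))\le3200(\nu+1)^2\,p\log(40p)$.
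\end{corollary}

Bilu and Parent \cite{BP} applied Runge's method to the cusps of split Cartan curves. They point out that this fails for non-split Cartan curves, whose cusps form a single Galois orbit. Theorem~\ref{T:Runge} uses the fibre over $j=0$ instead. For a fixed curve, inequalities of the shape (1) go back to Sprind\v{z}uk and Bombieri \cite{Bom}. What is needed here is the explicit and nearly linear dependence on $p$. The determinant argument giving it is an elementary form of Bost's method of slopes \cite{Bost}.

We deduce Theorem~\ref{T:Main} from Theorem~\ref{T:Runge} in Section~\ref{S:Main}. Theorem~\ref{T:Runge} and Corollary~\ref{C:j} are proved in Section~\ref{S:Runge}.

\subsection*{Idea behind the proof}
As in \cite{Chen}, we attach to a solution an elliptic curve over $\Q(\sqrt2)$ with a $3$-isogeny. We use the model $E_\alpha$ with
\[
\alpha=\frac{a+b^3\sqrt2}{2\sqrt2\,b^3}.
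\]
Its mod~$p$ representation comes from a Hilbert newform of level dividing $27$. A Hecke operator computed by hand shows that this form has complex multiplication. We obtain a point on a Cartan cover of the $\alpha$-line, of degree about $p^2/2$.

The fibre at $\alpha=\infty$ corresponds to $j=0$. By complex multiplication, its Galois orbits have only $O(p)$ elements. If $b$ is small or has few prime factors, a large part of $h(\alpha)$ comes from one place, and at that place our point is very close to one of these orbits. The product formula then bounds $h(\alpha)$.

\section{Proof of Theorem~\ref{T:Main}}\label{S:Main}

In this section $K=\Q(\sqrt2)$ and $\fq=(\sqrt2)$. The field $K$ has narrow class number one, and $3$ is inert in it. We need the following lemma, which is proved in Section~\ref{S:forms}.

\begin{lemma}\label{L:forms}
Let $f$ be a Hilbert newform over $K$ of parallel weight $2$, trivial character and level dividing $27$. Then either $f$ has complex multiplication by $K(\sqrt{-3})$, or the norm of $a_\fq(f)$ is a nonzero integer with no prime factor other than $2$, $3$, $7$.
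\end{lemma}

Let $(a,b,c)$ be as in Theorem~\ref{T:Main}. Then $\gcd(a,b)=1$. The integer $a$ is odd, since otherwise $c^p\equiv2\pmod4$. We may assume $a,b>0$. Put
\[
u=a+b^3\sqrt2,\qquad \bar u=a-b^3\sqrt2,\qquad w=u-\bar u=2\sqrt2\,b^3.
\]
The elements $u$, $\bar u$ and $6b$ are pairwise coprime, and $u\bar u=c^p$. The Frey curve
\[
E: Y^2+3\sqrt2\,b\,XY+uY=X^3,\qquad \Delta=-27u^3\bar u,\qquad c_4=9\sqrt2\,b\,(u-9\bar u),
\]
is isomorphic over $K$ to $E_\alpha$ with $\alpha=u/w$.

\begin{lemma}\label{L:Cartan}
The group $\rhobar_{E,p}(G_K)$ normalizes a Cartan subgroup.
\end{lemma}

\begin{proof}
Away from $3$ the model is minimal and semistable, and every valuation of $\Delta$ is divisible by $p$. At $\fq$ it reduces to $Y^2+Y=X^3$, so $a_\fq(E)=0$. At $3$ the reduction is potentially good and $\upsilon_3(\Delta)=3$. Hence the conductor exponent at $3$ is at most $3$, and the image of inertia is cyclic of order $4$ or non-abelian of order $12$ (see \cite{Kraus}).

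Suppose that $\rhobar_{E,p}$ is reducible, with diagonal characters $\theta$ and $\theta'$. The image of inertia at $3$ then has order $4$, so $\theta^4$ and $\theta'^4$ are unramified at all places not above $p$. At each $\fp\mid p$ one of $\theta,\theta'$ is unramified, and the other agrees on inertia with the cyclotomic character \cite[\S1.11--1.12]{Serre}. There are two cases.

If one of the characters, say $\theta$, is unramified at all $\fp\mid p$, then $\theta^4=1$. But $\theta(\mathrm{Frob}_\fq)$ is a root of $X^2+2$, which forces $p=3$.

Otherwise $p$ splits in $K$, and $\theta$ is ramified at exactly one $\fp\mid p$. Class field theory applied to the unit $1+\sqrt2$ gives $(1+\sqrt2)^4\equiv1\pmod\fp$. This is impossible, since $(1+\sqrt2)^4-1$ has norm $-32$.

So $\rhobar_{E,p}$ is irreducible. The curve $E$ is modular by \cite{FLS}. The level lowering theorem of Fujiwara, Jarvis and Rajaei, in the form \cite[Theorem~7]{FS}, removes from the level every multiplicative prime at which $p$ divides the valuation of the minimal discriminant. It applies because $p\ge17$ is unramified in $K$ and $E$ is semistable above $p$, with discriminant valuations divisible by $p$. Thus $\rhobar_{E,p}\sim\rhobar_{f,\varpi}$ for a newform $f$ as in Lemma~\ref{L:forms} and a prime $\varpi\mid p$ of its coefficient field.

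We have $a_\fq(f)\equiv a_\fq(E)=0\pmod\varpi$, so $f$ has complex multiplication by $K(\sqrt{-3})$. Let $\chi$ be the quadratic character of this extension. Then $\rhobar_{E,p}\simeq\rhobar_{E,p}\otimes\chi$, so there is $\varphi\in\GL_2(\F_p)$ with
\[
\rhobar_{E,p}(g)\,\varphi\,\rhobar_{E,p}(g)^{-1}=\chi(g)\varphi\qquad\text{for all }g\in G_K.
\]
It follows that $\varphi$ has trace zero, and $\F_p[\varphi]^\times$ is the required Cartan subgroup.
\end{proof}

Theorem~\ref{T:Runge} therefore applies to $\alpha=u/w$. As $u$ and $w$ are coprime,
\[
h(\alpha)=\tfrac12\log\max(u,w)+\tfrac12\log\max(|\bar u|,w),
\]
and hence
\begin{equation}\label{E:height}
\tfrac p2\log|c|\le h(\alpha)\le\log\max(u,w).
\end{equation}

For part (1), let $v$ be the real place at which $\sqrt2>0$, and put $Z=6C+3\log b$. By \eqref{E:height},
\[
2M_v\ge h(\alpha)-\log w-3C\ge H-Z.
\]
Therefore $4M_v^2\ge H^2-2HZ$; this also holds when $H<Z$, the right side being negative. Theorem~\ref{T:Runge}~(1) with $\delta=1$ gives
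\[
H-2Z\le48(p+1)C+\frac{32H}{(p-2)^2}.
\]
Since $p\ge17$, we get $\frac{193}{225}H\le(48p+60)C+6\log b$. Using \eqref{E:height} again,
\[
\log|c|<\frac{2H}p\le\frac{450}{193}\left(\Big(48+\frac{60}{17}\Big)C+\frac{6\log b}p\right)\le121\,C+\frac{14\log b}{p}.
\]

For part (2), note that $|\alpha|_v>1$ only if $v$ is real or divides $2b$. There are at most $r=2\nu+3$ such places, and $p\ge8r+2$. Theorem~\ref{T:Runge}~(2) gives $\log|c|<2H/p\le100r^2C$. \qed

\section{Runge's method on Cartan covers}\label{S:Runge}

Let $p\ge5$ and let $\omega$ be a primitive cube root of unity. Over $U=\mathbb{A}^1\setminus\{s^3=1\}$ we have the elliptic curve
\[
\cE_s:Y^2+3sXY+Y=X^3,\qquad\Delta=27(s^3-1),\qquad j=\frac{27s^3(9s^3-8)^3}{s^3-1}.
\]
If $s^3=1/\alpha$, the map $(X,Y)\mapsto(s^2X,s^3Y)$ is an isomorphism $E_\alpha\to\cE_s$.

Fix a type, split or non-split. Let $\cY\to U$ be the finite \'etale cover over $\Q$ whose fibre at $s$ is the set of Cartan subgroups of that type in $\Aut(\cE_s[p])$. Its degree is $n=p(p\pm1)/2$, so
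\begin{equation}\label{E:n}
n-1\ge(p+1)(p-2)/2.
\end{equation}

The curve $\cY$ is geometrically connected. Indeed, the family $E_\alpha$ over $Y_1(3)$ has geometric monodromy $\SL_2(\F_p)$ on the $p$-torsion. This group is perfect, so the monodromy is unchanged by the cyclic base change $\alpha=s^{-3}$. It acts transitively on the Cartan subgroups of each type.

The isomorphisms $\cE_s\to\cE_{\omega s}$, $(X,Y)\mapsto(\omega^2X,Y)$, induce an automorphism $\iota$ of $\cY$ of order $3$ lying over $s\mapsto\omega s$.

We need to know on which discs the cover splits. Let $w$ be a place of a number field $F$ and let $t\in U(F)$. Put
\[
\rho_w(t)=\frac{|t^3-1|_w}{\max(1,|t|_w)^2},\qquad
\theta_w=\begin{cases}|3|_w^{3/2}\,|p|_w^{p/(p-1)}&\text{if $w$ is finite},\\ 1/5&\text{if $w$ is infinite}.\end{cases}
\]
We have $5\cdot3^{3/2}p^{p/(p-1)}<40p$. Thus $\theta_w\ge e^{-C}$, and the product formula gives
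\begin{equation}\label{E:radii}
-\sum_wn_w\log\big(\theta_w\rho_w(t)\big)\le2h(t)+C.
\end{equation}
The next lemma is proved in Section~\ref{S:discs}.

\begin{lemma}\label{L:discs}
Over the completed algebraic closure of $F_w$, the preimage in $\cY$ of the disc $|s-t|_w<\theta_w\rho_w(t)$ is a disjoint union of $n$ copies of that disc.
\end{lemma}

We call these copies \emph{sheets}.

\begin{proof}[Proof of Theorem~\ref{T:Runge}]
We start with (1), and may assume $M_v>0$. Choose $s_0$ with $s_0^3=1/\alpha$. The Cartan subgroup in the hypothesis defines a point $P\in\cY$ above $s_0$. Let $F/K$ be a finite Galois extension over which $\omega$, $P$ and all points of $\cY$ above $0$ are defined. Put
\[
\Lambda=H/3=h(s_0)+2C/3,\qquad\eta=\tfrac13\log|\alpha|_v-C>0,\qquad\mu=n_v\eta=M_v/3.
\]

\emph{Step 1: a small orbit.}
Let $w$ be a place of $F$ above $v$. Then $|s_0|_w=e^{-\eta-C}<\theta_w$. So $P$ lies on the sheet through a unique point $Q(w)$ above $s=0$. Let $D$ be the set of the points $Q(w)$ for $w\mid v$, and let $d=\#D$.

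Let $\sigma\in\Gal(F/K)$ and write $\sigma s_0=\omega^ks_0$. The Cartan subgroup is stable under $G_K$, so $\sigma P=\iota^kP$. The rule $\sigma*Q=\iota^{-k}\sigma Q$ defines an action of $\Gal(F/K)$ on $\cY(F)$ which fixes $P$, and $Q(\sigma w)=\sigma*Q(w)$. As $\Gal(F/K)$ is transitive on the places above $v$, we obtain
\begin{equation}\label{E:share}
\sum_{w\mid v,\ Q(w)=Q}n_w=\frac{n_v}d\qquad\text{for each }Q\in D.
\end{equation}

The curve $\cE_0$ has complex multiplication by $\Z[\omega]$. Both $G_\Q$ and $\iota$ act on $\cE_0[p]$ through the normalizer $N_0$ of the Cartan subgroup $(\Z[\omega]/p)^\times$. Hence $D$ lies in one orbit of $N_0/\F_p^\times$, a group of order at most $2(p+1)$. If $v$ is real, the complex conjugation at $w$ fixes $Q(w)$ for the action $*$. It does not fix $\omega$, so it acts through a nontrivial element of $N_0/\F_p^\times$. In all cases,
\begin{equation}\label{E:d}
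d\le\delta(p+1).
\end{equation}

\emph{Step 2: a nonzero determinant.}
Choose a basis $\phi_1,\dots,\phi_n$ of $F(\cY)$ over $F(s)$ consisting of functions integral over $\OO_F[s]$. For a large integer $L$, let $V$ be the $F$-vector space with basis
\[
s^j\phi_i\qquad(1\le i\le n,\ 0\le j<L).
\]
Its dimension is $N=nL$. Implied constants below are independent of $L$.

For $R\in D\cup\{P\}$ and $k\ge0$, let $\ell_{R,k}(f)$ be the $k$-th Taylor coefficient of $f$ at $R$ in the parameter $s-s(R)$. Put $\beta=\mu/(4\Lambda)$. Give $\ell_{P,k}$ the weight $k/\beta$, and for $Q\in D$ give $\ell_{Q,k}$ the weight $k$. List these linear forms on $V$ by increasing weight, breaking ties arbitrarily. They span the dual of $V$, because $\cY$ is geometrically connected.

Let $\ell_1,\dots,\ell_N$ be the forms in the list that are not linear combinations of earlier ones. Let $\mathcal D\in F^\times$ be their determinant on the given basis of $V$, and put $V_m=\bigcap_{i<m}\ker\ell_i$. Every form preceding $\ell_m$ in the full list vanishes on $V_m$. So for $f\in V_m$:
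\begin{itemize}
\item if $\ell_m=\ell_{P,k}$, then $f$ vanishes to order at least $k$ at $P$, and at least $k/\beta$ at each point of $D$;
\item if $\ell_m=\ell_{Q,k}$, then $f$ vanishes to order at least $k$ at $Q$, and at least $\beta k$ at $P$.
\end{itemize}

For each place $w$ choose a basis $f_{1,w},\dots,f_{N,w}$ of $V\otimes F_w$ with $f_{m,w}\in V_m\otimes F_w$. We require that it differ from the given basis by a matrix in $\GL_N(\OO_{F_w})$ if $w$ is finite, and by a unitary matrix otherwise. The matrix $(\ell_i(f_{m,w}))$ is triangular, so $|\mathcal D|_w=\prod_m|\ell_m(f_{m,w})|_w$. The product formula reads
\begin{equation}\label{E:product}
\sum_{m=1}^NS_m=0,\qquad\text{where }S_m=\sum_wn_w\log|\ell_m(f_{m,w})|_w.
\end{equation}

\emph{Step 3: local estimates.}
Write $\ell_m=\ell_{R,k}$, $t=s(R)$ and $f=f_{m,w}$. Let $B_w$ be the supremum of $|f|_w$ on the sheet through $R$ given by Lemma~\ref{L:discs}. When $w\mid v$ is infinite, we take the supremum on the larger sheet over $|s|_w\le1/2$, a disc which also lies in $U$.

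On these sheets $|s|_w\le\max(1,|t|_w)$, except that a factor $2$ is needed when $w$ is infinite and $R=P$. The $\phi_i$ are bounded on them, and bounded by $1$ for almost all $w$. Since $h(s_0)+\log2\le\Lambda$, we obtain
\begin{equation}\label{E:sup}
\sum_wn_w\log B_w\le
\begin{cases}L\Lambda+O(\log L)&\text{if }R=P,\\ O(\log L)&\text{if }R\in D.\end{cases}
\end{equation}
Cauchy's inequality gives
\begin{equation}\label{E:Cauchy}
|\ell_m(f)|_w\le B_w\,\big(\theta_w\rho_w(t)\big)^{-k}.
\end{equation}

This can be improved when $w\mid v$ and $R\in\{P,Q(w)\}$, because these two points lie on one sheet. Suppose that $f$ vanishes to order at least $k'\in\Z_{\ge0}$ at the other point, whose $s$-coordinate we call $t'$. Write $f=(s-t)^k(s-t')^{k'}g$, so that $|\ell_m(f)|_w=|s_0|_w^{k'}|g(t)|_w$.

If $w$ is finite, then $\rho_w(t)=1$ and $|g|_w\le B_w\theta_w^{-k-k'}$. If $w$ is infinite, then $|s_0|_w<1/200$. In that case $\theta_w\rho_w(t)<1/4$, and the maximum principle on $|s|_w\le1/2$ gives $|g|_w\le4^{k+k'}B_w$. In both cases the right side of \eqref{E:Cauchy} may be multiplied by $e^{-\eta k'}$.

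Now sum over $w$, using \eqref{E:radii}, \eqref{E:share} and \eqref{E:sup}. If $\ell_m=\ell_{P,k}$, the improvement applies at every $w\mid v$, with $k'\ge k/\beta$. As $2h(s_0)+C\le2\Lambda$, we get
\[
S_m\le L\Lambda+k(2\Lambda-\mu/\beta)+O(\log L)=\Lambda(L-2k)+O(\log L).
\]
If $\ell_m=\ell_{Q,k}$, it applies at the places with $Q(w)=Q$, with $k'\ge\beta k$. This gives
\[
S_m\le-\kappa k+O(\log L),\qquad\text{where }\kappa=\frac{\beta\mu}d-C=\frac{\mu^2}{4\Lambda d}-C.
\]

\emph{Step 4: conclusion.}
We claim that
\begin{equation}\label{E:kappa}
\kappa\le\frac{d\Lambda}{2(n-1)^2}.
\end{equation}
We may assume $\kappa>0$. Suppose that $N_P$ of the forms $\ell_m$ are attached to $P$ and $N_D=nL-N_P$ to points of $D$. In the first group the indices $k$ are distinct, so their sum is at least $N_P(N_P-1)/2$. In the second each index occurs at most $d$ times, so the sum is at least $N_D^2/(2d)-N_D/2$. Now \eqref{E:product} gives
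\[
\frac{\kappa N_D^2}{2d}\le\Lambda N_P(L-N_P)+O(L\log L).
\]
Let $\xi\in[0,n]$ be a limit point of $N_P/L$ as $L\to\infty$. Then $\kappa(n-\xi)^2/(2d)\le\Lambda\xi(1-\xi)$. This forces $\xi\le1$, and \eqref{E:kappa} follows from $\xi(1-\xi)\le1/4$.

Inequality \eqref{E:kappa} is equivalent to
\[
M_v^2\le12dCH+\frac{2d^2H^2}{(n-1)^2}.
\]
Together with \eqref{E:n} and \eqref{E:d}, this proves (1).

For (2), choose $v$ with $n_v\log|\alpha|_v\ge h(\alpha)/r$. Then $M_v\ge H/r-4C$, and so $M_v^2\ge H^2/r^2-3CH$. Since $\delta\le2$ and $p-2\ge8r$, part (1) gives
\[
\frac H{r^2}\le(24p+27)C+\frac{32H}{(p-2)^2}\le(24p+27)C+\frac H{2r^2}.
\]
As $p\ge29$, we conclude that $H\le50r^2pC$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:j}]
Choose $\alpha$ with $j(E_\alpha)=j(E)$, and let $K=\Q(\alpha)$. Then $[K:\Q]\le4$ and $E_\alpha$ is a quadratic twist of $E$ over $K$, so Theorem~\ref{T:Runge} applies. By \eqref{E:Ealpha}, a finite place with $|\alpha|_v>1$ has $|j(E)|_v<1$. We may therefore take $r=4\nu+4$. Finally, $h(j(E))\le4h(\alpha)+\log(27\cdot17^3)\le4H$.
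\end{proof}

\subsection{A lemma on discs}\label{S:discs}

\begin{proof}[Proof of Lemma~\ref{L:discs}]
We drop $w$ from the notation and write $\rho=\rho_w(t)$. If $w$ is infinite, every cube root of unity is at distance at least $\rho/4$ from $t$. The disc is then a simply connected subset of $U$, and there is nothing more to prove.

Let $w$ be finite. Every cube root of unity is now at distance at least $\rho$ from $t$. Let $\OO$ be the valuation ring of the completed algebraic closure, and let $A=\OO[[T]]$. Write $s=t+\varpi T$ with $|\varpi|=|3|^{3/2}\rho$. Recall that an analytic function without zeros on $|T|<1$ is a constant times an element of $1+TA$.

We claim that on $|T|<1$ the curve $\cE_s$ is a quadratic twist of one of the following:
\begin{itemize}
\item an elliptic curve over $A$;
\item a Tate curve with parameter in $q_0(1+TA)$, where $q_0$ is a constant.
\end{itemize}
For the second alternative it suffices to show that $j\in j_0(1+TA)$ with $|j_0|>1$.

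Suppose $|3|=1$. If $|t|\le1$ and $|t^3-1|=1$, then $\cE_s$ is an elliptic curve over $A$. Otherwise none of $s$, $9s^3-8$, $s^3-1$ vanishes on the disc, and $|j|>1$. This proves the claim in this case.

Suppose $|3|<1$. On $|s-t|<\rho$ the function $1-s^3$ has an analytic square root $g$. We have $(1+g)(1-g)=s^3$, and the two factors have no common zero. Changing the sign of $g$ if necessary, we may assume that $1+g$ has no zeros. By the binomial series, $1+g$ has an analytic cube root $\gamma$ on $|T|<1$. The functions
\[
e_i=\omega^i\gamma+s/(\omega^i\gamma),\qquad i=0,1,2,
\]
are the roots of $e^3-3se-2$, and the $-e_i^{-2}$ are the roots of $4X^3+(3sX+1)^2$. Hence $\cE_s$ is a quadratic twist of a Legendre curve whose parameter $\lambda$ is analytic on $|T|<1$ and omits $0$ and $1$. Reordering the roots, we may assume $|\lambda|\le|1-\lambda|=1$. The first alternative holds if $|\lambda|=1$, and the second if $|\lambda|<1$. The claim follows.

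Quadratic twisting does not change $\cY$. It remains to show, in both alternatives, that the $p$-torsion points at $T=0$ extend to torsion sections over $|T|<|p|^{p/(p-1)}$. For the Tate curve this holds because elements of $1+TA$ have $p$-th roots on that disc.

For an elliptic curve over $A$, it is clear if $|p|=1$, the $p$-torsion being \'etale. If $|p|<1$, use smoothness to lift the given point to an $A$-valued point $\xi$. Then $p\xi$ lies in the formal group and has parameter in $TA$. The series $\exp(p^{-1}\log(p\xi))$ converges for $|T|<|p|^{p/(p-1)}$. Subtracting this point from $\xi$ gives the required section.
\end{proof}

\section{A lemma on Hilbert newforms}\label{S:forms}

Here $K=\Q(\sqrt2)$ and $\fq=(\sqrt2)$. We use the Jacquet--Langlands correspondence in the form described in \cite{DV}.

The quaternion algebra $(-1,-1)_K$ is unramified at all finite places, and its mass is $\frac12\zeta_K(-1)=1/24$. A maximal order containing the binary octahedral group therefore has class number one, and its unit group modulo scalars is $\Gamma\simeq S_4$. The three classes of elements of reduced norm generating $\fq$ are represented by the rotations through $\pi/4$ about the coordinate axes.

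Let $\OO_3$ be the completion of $\OO_K$ at $3$. It has residue field $\F_9$ and contains a primitive eighth root of unity $\zeta$. Put $i=\zeta^2$, $G=\PGL_2(\OO_3)$ and $D_u=\diag(u,1)$. Under the usual splitting of the quaternions over $\Q(\zeta)$,
\[
\Gamma=\langle D_i,R\rangle\subset G,\qquad R=\begin{pmatrix}1&1\\1&-1\end{pmatrix},
\]
and one of the three rotations is $\tau=D_\zeta$. The cusp forms of parallel weight $2$ and level $3^k$ are the functions on $\Gamma\backslash G/\Gamma_0(3^k)$ modulo constants. The Hecke operator at $\fq$ is
\begin{equation}\label{E:Hecke}
\cT\phi(g)=\phi(\tau g)+\phi(\tau Rg)+\phi(\tau RD_ig)=\sum_{k=0}^2\phi(\tau\gamma^kg).
\end{equation}
Here $\gamma$ is any element of order $3$ in $\Gamma$. The two expressions agree because $\Gamma\cap\tau^{-1}\Gamma\tau$ has order $8$.

The group $\Gamma$ has two orbits on $\PP^1(\F_9)$:
\begin{itemize}
\item $\{\infty,0,\pm1,\pm i\}$, where the stabilizer of $\infty$ is $\langle D_i\rangle$;
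\item $\{\pm\zeta,\pm i\zeta\}$, where the stabilizer of $\zeta$ is isomorphic to $S_3$.
\end{itemize}
Put $g_0=\tau R$, so that $g_0\infty=\zeta$. The stabilizer of $\zeta$ is generated by $g_0D_{-1}g_0^{-1}$ and an element $\gamma$ of order $3$.

Let $I\subset G$ be the group of classes of matrices
\[
\begin{pmatrix}e&x\\3y&e'\end{pmatrix}\qquad\text{with }e\equiv e'\equiv1\pmod3.
\]
Reducing $(x,y)$ modulo $3$ gives a homomorphism from $I$ onto $\F_9^2$. The element $g_0^{-1}\gamma g_0$ lies in $I$; write $(x_0,y_0)$ for its image. It has a representative of trace $-1$ and determinant $1$, for which $(e-e')^2+12xy=-3$. Hence $x_0y_0=-1$.

\begin{proof}[Proof of Lemma~\ref{L:forms}]
\emph{Levels $1$, $3$ and $9$.}
There are no cusp forms of level $1$. At level $3$ a function is given by its values $(A,B)$ on the two orbits, and $\cT(A,B)=(A+2B,3A)$. So there is one newform, and it has $a_\fq=-2$.

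Next we count the orbits of $\Gamma$ on $\PP^1(\OO_3/9)$. On the nine points above $\infty$, the stabilizer acts through multiplication by $i$ on $\F_9$, with three orbits. On the nine points above $\zeta$ it acts through $z\mapsto z+y_0$ and $z\mapsto-z$, with two orbits. Removing the constants and the two oldforms leaves two newforms of level $9$. One is the twist of the level $3$ form by $K(\sqrt{-3})/K$, and has $a_\fq=2$. Call the other $f_9$.

\emph{Level $27$.}
The kernel of $I\to\F_9^2$ and the diagonal matrices generate a conjugate of $\Gamma_0(27)$ in $\PGL_2(K_3)$. Fix a nontrivial character $\psi$ of $\F_3$. We decompose the functions invariant under the kernel according to the characters $\psi(\Tr(t_1x+t_2y))$ of $I$, which the diagonal matrices permute preserving $t_1t_2$.

The characters with $t_1t_2=0$ contribute only sums of functions invariant under conjugates of $\Gamma_0(9)$. So the newforms of level $27$ occur, with their multiplicities, in $\bigoplus_{t\in\F_9^\times}\cA_t$. Here $\cA_t$ is the space of functions on $\Gamma\backslash G$ that transform under $I$ by $\psi(\Tr(x+ty))$.

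A function $\phi\in\cA_t$ is determined by the values
\[
A(u)=\phi(D_u)\quad(u\in\langle\zeta\rangle/\langle i\rangle),\qquad
B(u)=\phi(g_0D_u)\quad(u\in\langle\zeta\rangle/\{\pm1\}).
\]
The only constraint comes from $\gamma$. The element $D_u^{-1}g_0^{-1}\gamma g_0D_u$ maps to $(x_0/u,\,y_0u)$. Call $u$ \emph{admissible} if $\beta=x_0/u$ satisfies
\begin{equation}\label{E:adm}
\Tr_{\F_9/\F_3}(\beta-t/\beta)=0.
\end{equation}
Then $B(u)$ is arbitrary if $u$ is admissible, and zero otherwise. Since $\tau g_0=D_iR\in\Gamma$, the two expressions in \eqref{E:Hecke} give
\[
\cT\phi(D_u)=A(\zeta u)+B(u)+B(iu),\qquad
\cT\phi(g_0D_u)=3A(u)\quad\text{for admissible }u.
\]
Let $n_+$ and $n_-$ be the numbers of solutions $\pm\beta$ of \eqref{E:adm} that are squares and non-squares in $\F_9$, respectively. Eliminating the $B(u)$ shows that the characteristic polynomial of $\cT$ on $\cA_t$ is
\[
X^{n_++n_--2}\big((X^2-3n_+)(X^2-3n_-)-X^2\big).
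\]
Solving \eqref{E:adm} in $\F_9=\F_3(i)$ gives the following table.
\[
\begin{array}{c|c|c|c}
t&\beta\text{ up to sign}&(n_+,n_-)&\text{characteristic polynomial}\\ \hline
1&1,\ i&(2,0)&X^2(X^2-7)\\
-1&i,\ 1+i,\ 1-i&(1,2)&X(X^4-10X^2+18)\\
\pm i&1\mp i&(0,1)&X(X^2-4)\\
1\pm i&1,\ 1\pm i&(1,1)&X^4-7X^2+9\\
-1\pm i&\text{none}&(0,0)&X^2-1
\end{array}
\]
The norms of the nonzero eigenvalues involve only the primes $2$, $3$ and $7$. The eigenvalue $0$ has total multiplicity $5$. Thus at most six newforms of level dividing $27$ fail the second alternative of the lemma, namely $f_9$ and at most five of level $27$.

\emph{Forms with complex multiplication.}
The prime $\fq$ is inert in $K'=K(\omega)$, so every newform of level dividing $27$ with complex multiplication by $K'$ has $a_\fq=0$. It suffices to construct six such forms.

Every totally positive unit of $K$ is a square. Hence $\OO_{K'}^\times$ is generated by $-1$, $\omega$ and $1+\sqrt2$. Let $\Phi$ be one of the four CM types of $K'$, and write $N_\Phi(z)=\prod_{\sigma\in\Phi}\sigma(z)$. The group $(\OO_{K'}/3)^\times$ is isomorphic to $\F_9^\times\times\F_9$, and $\omega$ has order $3$ in it. So it has three characters $\epsilon$ that restrict to the quadratic character of $\F_9^\times$ and satisfy $\epsilon(\omega)N_\Phi(\omega)=1$.

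For each of them $\epsilon N_\Phi$ is trivial on units, because $1+\sqrt2$ has norm $-1$ and is a non-square modulo $3$. Thus $(z)\mapsto\epsilon(z)N_\Phi(z)$ extends to a Hecke character of $K'$ of conductor dividing $3$. The extension $K'/K$ has discriminant $(3)$. The associated newform therefore has parallel weight $2$, trivial character and level dividing $27$.

We obtain twelve Hecke characters in this way. Two of them give the same newform only if they are equal or conjugate over $K$. This yields the six forms required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} Y. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. \textbf{173} (2011), 569--584.

\bibitem{Bom} E. Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. \textbf{105} (1983), 295--308.

\bibitem{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

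\bibitem{Chen} I. Chen, \emph{On the equations $a^2-2b^6=c^p$ and $a^2-2=c^p$}, LMS J. Comput. Math. \textbf{15} (2012), 158--171.

\bibitem{DV} L. Demb\'el\'e and J. Voight, \emph{Explicit methods for Hilbert modular forms}, in: Elliptic curves, Hilbert modular forms and Galois deformations, Birkh\"auser, 2013, 135--198.

\bibitem{F} N. Freitas, \emph{On the Fermat-type equation $x^3+y^3=z^p$}, Comment. Math. Helv. \textbf{91} (2016), 295--304.

\bibitem{FLS} N. Freitas, B. V. Le Hung and S. Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. \textbf{201} (2015), 159--206.

\bibitem{FS} N. Freitas and S. Siksek, \emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}, Compos. Math. \textbf{151} (2015), 1395--1415.

\bibitem{KP} E. Katz and K. Pratt, \emph{On the Lebesgue--Nagell equation $x^2-2=y^p$}, arXiv:2507.12397.

\bibitem{Kraus} A. Kraus, \emph{Sur le d\'efaut de semi-stabilit\'e des courbes elliptiques \`a r\'eduction additive}, Manuscripta Math. \textbf{69} (1990), 353--385.

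\bibitem{L} D. Lombardo, \emph{Interpolation determinants and the Lebesgue--Nagell equation $a^2-D=b^p$}, arXiv:2609.23899.

\bibitem{Serre} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\end{thebibliography}

\end{document}
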